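# The quasi-symmetry conjecture is false for smooth metrics in every dimension $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quasi-symmetry conjecture asserts that on a closed smooth Riemannian manifold the sets where a nonconstant Laplace eigenfunction is positive and negative have comparable volumes. It is known for analytic metrics and on surfaces. We disprove it in all other dimensions, with a power rate. Every closed connected manifold of dimension $n\ge3$ has a $C^\infty$ metric with eigenfunctions satisfying $\operatorname{vol}\{u_j>0\}\le\lambda_j^{-\kappa}$, where $\kappa=\kappa(n)>0$. For the same metric, every measurable set is a limit of positivity sets of eigenfunctions, and Yau's nodal upper bound fails by a power of $\lambda$. On $S^n$ the metric can be arbitrarily close to the round one.

## 1. Introduction

Let $(M,g)$ be a closed connected smooth Riemannian $n$-manifold, and let $u\not\equiv0$ be real with $-\Delta u=\lambda u$, $\lambda>0$. Two companion conjectures describe the nodal geometry of $u$; see [LM, §1]. Yau's conjecture predicts $\mathcal H^{n-1}\{u=0\}\asymp\sqrt\lambda$. The *quasi-symmetry conjecture* predicts
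$$c_g\le\frac{\operatorname{vol}\{u>0\}}{\operatorname{vol}\{u<0\}}\le C_g .$$

### Previous results

Donnelly and Fefferman [DF] proved both conjectures for analytic metrics. On smooth surfaces, Nazarov, Polterovich and Sodin [NPS] showed that local sign asymmetry is at most polylogarithmic in $\lambda$. Quasi-symmetry on smooth surfaces is due to Logunov and Nazarov, in work reported in [MW].

For smooth metrics with $n\ge3$, the known lower bounds are negative powers of $\lambda$. Mangoubi [Ma] proved local bounds of this kind. Globally, $\int u=0$ and the estimate $\|u\|_1\ge c\lambda^{-(n-1)/8}\|u\|_2$ of Sogge and Zelditch [SZ] give
$$\operatorname{vol}\{u>0\}\ge c\,\lambda^{-(n-1)/4}.\tag{1}$$
The volume ratio need not tend to $1$ [MT], but to my knowledge no example with an unbounded ratio was known.

For a Euclidean harmonic function that vanishes at the centre of the unit ball and has doubling index $N$, Wang [W] recently proved the sharp bound
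$$\operatorname{vol}\bigl(\{u>0\}\cap B_{1/2}\bigr)\ge c\,(\log(1+N))^{1-n}.\tag{2}$$

For nodal volume and smooth metrics, Logunov proved Yau's lower bound and a polynomial upper bound [L1, L2]. Three recent preprints of OpenAI show that Yau's upper bound holds on surfaces [O1], fails without a rate on $S^3$ and $S^2\times T^2$ [O2], and fails by a power on $S^4\times S^1$ and its products [O3].

### New results

**Theorem 1.** *For every $n\ge3$ there is $\kappa=\kappa(n)>0$ such that every closed connected smooth $n$-manifold $M$ carries a $C^\infty$ metric with the following three properties. In each, $u_j$ denotes a sequence of real eigenfunctions with simple eigenvalues $\lambda_j\to\infty$.*

*(a) There is a sequence with $\operatorname{vol}\{u_j>0\}\le\lambda_j^{-\kappa}$.*

*(b) For every measurable $E\subset M$ there is a sequence with $\operatorname{vol}(E\,\triangle\,\{u_j>0\})\to0$.*

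*(c) There is a sequence with $\mathcal H^{n-1}\{u_j=0\}\ge\lambda_j^{1/2+\kappa}$.*

*On $S^n$ the metric can be chosen in any $C^\infty$ neighbourhood of the round metric.*

Part (a) disproves the quasi-symmetry conjecture. By (1), a power rate is the worst possible; we do not optimize $\kappa$. Part (c) is the first power-law failure of Yau's bound in dimensions three and four, and it holds on every manifold. The theorem also shows that no logarithmic bound like (2) holds for smooth metrics in dimension at least four.

**Corollary 2.** *For $M$ as in Theorem 1, there are harmonic functions $w_j$ on $M\times\mathbb R$ and balls $B_j$ of a fixed radius, centred at zeros of $w_j$ in $M\times\{0\}$, with the following property. The doubling index of $w_j$ on $B_j$ is at most $N_j\to\infty$, and $\operatorname{vol}(\{w_j>0\}\cap B_j)\le CN_j^{-2\kappa}$.*

*Proof.* Take $w_j(x,\tau)=u_j(x)e^{\sqrt{\lambda_j}\tau}$ with $u_j$ from (a). The estimate $\sup_{2B}|u_j|\le e^{C\sqrt{\lambda_j}}\sup_B|u_j|$ of [DF], valid for smooth metrics, allows $N_j=C\sqrt{\lambda_j}$. ∎

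### Method and credit

Write $\lambda=k^2$. We follow the scheme of [O2, O3]:

1. Build an envelope $e^{k\Psi}$ satisfying a Hessian inequality.
2. Place complex WKB packets (compare [DSZ]) under it, with random coefficients.
3. Correct the metric so that their sum becomes an eigenfunction with a simple eigenvalue.

The Hessian inequality, the use of transverse corrugations (in the spirit of Nash [N]) and the form of the metric correction all appear in those papers. We prove every step we use, since our envelopes are only Lipschitz and have structure below the wavelength $1/k$.

The new ingredient is the envelope. We control the sign in *lakes*. A lake is a well of $\Psi$ in which the dominant term is a local solution of $(\Delta+k^2)v=0$ that has one sign. Such a solution exists only at or below the wavelength. Yet the well must be much deeper than $(\log k)/k$, or the cutoff errors would destroy the smoothness of the metric. So $|\nabla\Psi|$ has to be large on nearly all of $M$, whereas [O2, O3] make only its integral large.

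We achieve this by a recursion on cubes that discards nothing: the parts damaged by one corrugation are repaired by later ones. A cost function shows that the slope grows like a power of the inverse scale outside a polynomially small set. It also shows that, below the wavelength, lakes then fill all but a polynomially small volume.

## 2. Two local modifications

In this section constants depend only on $n\ge3$. We write $D$ for coordinate derivatives and $\nabla$ for covariant derivatives.

For $s\in[0,\infty]$, at a point where $p=\nabla\psi\ne0$, put
$$\mathcal A^s\psi=\max_{\xi\perp p,\ |\xi|=1}\nabla^2\psi(\xi,\xi)+\nabla^2\psi(v,v),\qquad v=\frac{p}{\sqrt{s^{-2}+|p|^2}},$$
with $v=0$ if $s=0$. Note that $|v|\le1$, and that $p\mapsto v$ has derivative $O(1/|p|)$ uniformly in $s$.

We call $\psi$ *admissible* at the point if $p\ne0$ and $\mathcal A^s\psi>0$. This condition is open in $s$, the 1-jet of $g$ and the 2-jet of $\psi$. It is preserved when the Hessian increases. On $M$ we use $\mathcal A=\mathcal A^1$; other values of $s$ arise by rescaling.

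Consider data $(g,\psi,s)$ on a subset of $\mathbb R^n$, where the matrix of $g$ has eigenvalues in $[0.99,1.01]$. Cubes are closed and axis-parallel, and $Q_0=[-\frac12,\frac12]^n$. For a cube $Q$ with centre $x_Q$ and side $r$, put $p_Q=\nabla\psi(x_Q)$ and define the *normalized data*
$$g^Q(y)=g(x_Q+ry),\qquad \psi^Q(y)=\frac{\psi(x_Q+ry)-\psi(x_Q)}{r|p_Q|},\qquad s^Q=s|p_Q|.$$
Then $\mathcal A^{s^Q}\psi^Q=(r/|p_Q|)\,\mathcal A^s\psi$. Normalizing to $Q$ and then to a subcube is the same as normalizing directly to that subcube.

**Definition.** The cube $Q$ is a *cell of level $t$* for $\psi$ if
$$|Dg^Q|,\ |D^2\psi^Q|\le t^9\quad\text{and}\quad|D^2g^Q|,\ |D^3\psi^Q|\le t^{11}\quad\text{on }2Q_0,$$
and $\mathcal A^{s^Q}\psi^Q\ge t^{10}$ on $Q_0$.

Larger levels are better. We write $r\simeq a$ for $a/2<r\le a$.

**Lemma 3 (subdivision).** *Let $0<\mu\le\frac12$, and let $Q$ have side $r\simeq\mu^{47}$. Suppose that $|Dg|,|D^2g|,|D^2\psi|,|D^3\psi|\le1/\mu$ on $2Q$, and that $\mu\le|\nabla\psi|\le1/\mu$ and $\mathcal A^s\psi\ge\mu$ on $Q$. Then $Q$ is a cell of level $\mu^5$.*

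*Proof.* The three conditions follow from $r\mu^{-2}\le\mu^{45}$, $r^2\mu^{-2}\le\mu^{55}$ and $r\mu^2\ge\mu^{50}$. ∎

**Lemma 4 (corrugation).** *There is $t_*>0$ with the following property. Let $Q_0$ be a cell of level $t\le t_*$ for normalized data $(g,\psi,s)$. Then there is $0\le h\in C_c^\infty(\operatorname{int}Q_0)$ such that $\psi'=\psi+h$ satisfies:*

*(i) $|\nabla\psi|,|\nabla\psi'|\in[0.9,1.1]$ on $2Q_0$, and for all $0<\gamma\le1$,*
$$\int_{Q_0}|\nabla\psi'|^{-\gamma}dy\le(1-\gamma t^{15})\int_{Q_0}|\nabla\psi|^{-\gamma}dy .$$

*(ii) Every dyadic subcube of side $\simeq t^{517}$ is a cell of level $t^{55}$ for $\psi'$.*

*(iii) The dyadic subcubes of side $\simeq t^7$ are cells of level $t^{5/6}$ for $\psi'$, apart from exceptional ones of total volume at most $\frac12t^{3/4}$.*

*Proof.* Let $p_0,v_0$ be the values of $p,v$ at $0$, and let $\xi_0$ attain the maximum in $\mathcal A^s\psi(0)$. Since $n\ge3$, there is a $g(0)$-unit vector $e$ orthogonal to $p_0$ and $\xi_0$. Put $\ell(y)=g(0)(e,y)$.

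Let $f\ge0$ be the 1-periodic extension of $\frac12(\tau-\frac12)^2$, $0\le\tau\le1$, mollified at scale $t$ by an even kernel. Then $f'(\tau)=\tau-\frac12$ on $[t,1-t]$. Everywhere, $|f|,|f'|\le1$, $|f''|\le C/t$ and $|f'''|\le C/t^2$.

Take $\chi\in C_c^\infty(\operatorname{int}Q_0)$ with $0\le\chi\le1$, $|D^j\chi|\le Ct^{-j}$ for $j\le3$, and $\chi=1$ at points of $Q_0$ at distance at least $t$ from $\partial Q_0$. Set
$$h=t^{13}\chi\,f(\ell/t^6).$$
Then
$$Dh=t^7\chi f'\ell+O(t^{12}),\qquad D^3h=O(t^{-7}),$$
$$D^2h=t\chi f''\,\ell\otimes\ell+t^7f'\,(\ell\otimes D\chi+D\chi\otimes\ell)+O(t^{11}).\tag{3}$$
In particular $\nabla\psi=p_0+O(t^9)$ and $\nabla\psi'=p_0+O(t^7)$.

*Proof of (ii).* At $y\in Q_0$ choose a unit vector $\xi\perp\nabla\psi'$ with $\xi=\xi_0+O(t^7)$. The vector $v'$ associated with $\psi'$ is $v_0+O(t^7)$. Hence $\ell(\xi)$ and $\ell(v')$ are $O(t^7)$.

Evaluated on $(\xi,\xi)$ or $(v',v')$, the three terms in (3) are therefore $O(t^{14})$, $O(t^{13})$ and $O(t^{11})$. The Christoffel term in $\nabla^2h$ is $O(t^{16})$. Also $\nabla^2\psi(y)=\nabla^2\psi(0)+O(t^{11})$ and $\nabla^2\psi=O(t^9)$. Thus
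$$\mathcal A^s\psi'\ge t^{10}-Ct^{11}\quad\text{on }Q_0 .$$
Now apply Lemma 3 with $\mu=t^{11}$.

*Proof of (iii).* Call a subcube $Q'$ of side $\simeq t^7$ exceptional unless $\chi=1$ and $f''(\ell/t^6)=1$ on $2Q'$. Exceptional cubes lie in a boundary layer of width $O(t)$, or in parallel slabs of width $O(t^7)$ and spacing comparable to $t^6$. Their total volume is $O(t)$.

For any other $Q'$ we have $D^3h=0$ and $\nabla^2\psi'=t\,\ell\otimes\ell+O(t^9)$ on $2Q'$. Testing with $\xi=e+O(t^7)$ gives $\mathcal A^s\psi'\ge t/2$. After normalization to $Q'$, the quantities in the definition of a cell are respectively $O(t^8)$, $O(t^{25})$ and at least $ct^8$. Since $\frac{45}6<8<\frac{50}6$ and $\frac{55}6<25$, the cube $Q'$ is a cell of level $t^{5/6}$.

*Proof of (i).* For covectors $\eta$ put $F(y,\eta)=|\eta|_{g(y)}^{-\gamma}$. We expand $F(y,D\psi+Dh)$ about $D\psi$.

We have $F_\eta(y,D\psi(y))=F_\eta(0,D\psi(0))+O(\gamma t^9)$ and $\int Dh\,dy=0$. So the linear term has integral $O(\gamma t^{16})$.

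For $\eta$ between $D\psi$ and $D\psi'$ we have $\langle Dh,\eta\rangle=O(t^{12})$. Hence
$$F_{\eta\eta}[Dh,Dh]=\gamma|\eta|^{-\gamma-2}\Bigl(-|Dh|^2+(\gamma+2)\frac{\langle Dh,\eta\rangle^2}{|\eta|^2}\Bigr)\le-c\gamma|Dh|^2+C\gamma t^{24}.$$
Since $\int|Dh|^2dy\ge ct^{14}$, the integral of $F$ decreases by at least $c\gamma t^{14}$. This proves (i) for small $t_*$. ∎

We fix $t_*$ so small that, in addition, $t_*^{1/1000}\le\frac12$, and every normalized cell of level at most $t_*$ satisfies $|\nabla^2\psi|+|\nabla^3\psi|\le\frac12$ on $2Q_0$.

For a cutoff function $\vartheta$, write $T(\vartheta)=\operatorname{supp}\vartheta\cap\operatorname{supp}(1-\vartheta)$.

**Lemma 5 (lake).** *There is $\mu_*\in(0,t_*)$ with the following property. Let $Q_0$ be a cell of level $t\in[t_*^{6/5},t_*]$ for normalized data $(g,\psi,s)$. Then there are $h_+,h_-,\vartheta\in C_c^\infty(\operatorname{int}Q_0)$, a cube $L\subset Q_0$ and a number $c_L$, all from a finite list depending only on $n$, such that $h=\max(h_+,h_-)$ satisfies:*

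*(i) $h\ge0$, $|L|\ge\mu_*$, $0\le\vartheta\le1$, and $\vartheta=1$ near $L$.*

*(ii) $\psi+h\le c_L-\mu_*$ on $L$, and $\psi+h\ge c_L+\mu_*$ on $T(\vartheta)$.*

*(iii) $\overline{Q_0\setminus L}$ is tiled by dyadic cubes $Q'$ of side $\simeq\mu_*^{47}$. For each there is a sign such that $h=h_\pm$ and $\mu_*\le|\nabla(\psi+h_\pm)|\le1/\mu_*$ on $Q'$, and $Q'$ is a cell of level $\mu_*^5$ for $\psi+h_\pm$.*

*Proof.* The data in question have compact closure in $C^1(2Q_0)\times C^2(2Q_0)\times[0,\infty]$. Every element of the closure is admissible on $Q_0$.

For each such element we construct $h_\pm,\vartheta,c_L$, a cube $L$ with dyadic rational vertices, and a hyperplane $\{y_j=a\}$ with $a$ dyadic rational. They will satisfy (i) and (ii) for some positive $\mu_*$, and also:

(iii′) On the compact set $\overline{Q_0\setminus L}\cap\{\pm(y_j-a)\ge0\}$, we have $h=h_\pm$ and $\psi+h_\pm$ is admissible.

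The same objects then work for all nearby data. A finite covering and Lemma 3 give the lemma, with $\mu_*$ small.

Fix the data. Below, norms and inner products of $y$ and $z$ are those of $g(0)$.

*Step 1: convexity near the origin.* Let $0\le\chi_0\in C_c^\infty(\operatorname{int}Q_0)$ equal $1$ on $\frac12Q_0$. Fix $\delta_0>0$ such that $\psi+\delta_0\chi_0$ is admissible on $Q_0$, and fix $A>|\nabla^2\psi(0)|$.

Since $\int_0 d\tau/\tau$ diverges, for every $\delta>0$ there is a smooth $m:[0,\infty)\to[0,A]$ that equals $A$ near $0$, is supported in $[0,\delta)$, and satisfies $|\tau m'(\tau)|\le\delta$. Put $h_1(y)=-\int_{|y|}^\infty\tau m(\tau)\,d\tau$. Then $|h_1|\le A\delta^2$, $|Dh_1|\le A\delta$ and $D^2h_1\ge-\delta I$.

For small $\delta$, the function $\tilde\psi=\psi+\delta_0\chi_0+h_1$ is therefore admissible on $Q_0$ and satisfies $\tilde\psi\ge\psi$. Its gradient $p$ at $0$ is a unit vector, and $\nabla^2\tilde\psi(0)>0$.

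*Step 2: a model well.* Call a symmetric form with eigenvalues $\lambda_1\le\dots\le\lambda_n$ *robust* if $\lambda_{n-1}>\max(0,-\lambda_1)$. This condition is open and is preserved by adding a nonnegative form. A function with robust Hessian and nonzero gradient is admissible for every $s$: choose $\xi$ in the span of the top two eigenvectors.

Let $F(z)=\langle p,z\rangle+4|z|^{1/4}$. Its Hessian is $|z|^{-7/4}(I-\frac74\hat z\otimes\hat z)$, where $\hat z=z/|z|$. This is robust because $n\ge3$. The only critical point of $F$ in $z\ne0$ is $-p$, and there the Hessian $H$ has inverse $I-\frac73p\otimes p$.

We remove this critical point by a crease. Choose a coordinate $j$ with $p_j^2\le1/2.97$, and let $\ell$ be the $g(0)$-gradient of $z_j$. Then
$$\langle H^{-1}\ell,\ell\rangle=|\ell|^2-\tfrac73p_j^2\ge\tfrac1{1.01}-\tfrac7{8.91}>0 .$$
Let $\chi_1\ge0$ be smooth, supported in $\{|z+p|<\frac14\}$ and equal to $1$ near $-p$. Put
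$$G_\pm(z)=4|z|^{1/4}\pm\delta_1\chi_1(z)(z_j+p_j),\qquad F_\pm=\langle p,z\rangle+G_\pm .$$
For small $\delta_1>0$, the Hessian of $F_\pm$ is robust for $z\neq0$, and its only critical point is $-p\mp\delta_1H^{-1}\ell+O(\delta_1^2)$. At that point $\pm(z_j+p_j)<0$. So $F_\pm$ has no critical point in the half-space $\{\pm(z_j+p_j)\ge0\}$, where it equals $\max(F_+,F_-)$.

On $\{\frac14\le|z|\le\frac12\}$ we have $F_\pm=F>2$. Fix $\eta>0$ such that $F<\frac12$ on $[-2\eta,2\eta]^n\subset\{|z|<\frac14\}$. Make $G_\pm$ smooth by multiplying it by a function with values in $[0,1]$ that vanishes near $0$ and equals $1$ outside $(-\eta/2,\eta/2)^n$.

*Step 3: inserting the well.* Choose $\rho\in(0,\frac14)$ so that on $\{0<|y|\le\rho\}$ we have $\nabla^2\tilde\psi>0$ and $|D\tilde\psi|\ge\frac34$, and $\nabla^2|y|^{1/4}$ is robust. Let $\chi_2\ge0$ be smooth, supported in $\{|y|<\rho\}$ and equal to $1$ for $|y|\le\rho/2$. For small $\tau>0$ with $a=-\tau p_j$ dyadic rational, define $h_\pm$ by
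$$\psi+h_\pm=\tilde\psi+\tau\chi_2(y)\,G_\pm(y/\tau).$$
Then $h\ge0$. Let $L=[-l,l]^n$ with $l\in[\eta\tau,2\eta\tau]$ dyadic rational. We check (iii′) for small $\tau$ in three regions.

- On $|y|\ge\rho/2$, the added term tends to $0$ in $C^2$.
- On $2\tau\le|y|\le\rho/2$, the Hessian is robust. The added gradient has length at most $2^{-3/4}<\frac34$, so there is no critical point.
- On $|y|\le2\tau$, put $z=y/\tau$. The function $\tau^{-1}(\psi+h_\pm-\tilde\psi(0))$ tends to $F_\pm$ in $C^2$, and $g(\tau z)\to g(0)$ in $C^1$. So Step 2 applies.

Finally take $c_L=\tilde\psi(0)+\tau$, and let $\vartheta$ equal $1$ for $|y|\le\tau/4$ and $0$ for $|y|\ge\tau/2$. The bounds $F<\frac12$ and $F>2$ give (ii). ∎

## 3. The background metric and the main proposition

Write the unit sphere metric as $d\theta^2+\cos^2\theta\,g_{S^{n-1}}$. Let $\Sigma=\{\theta=0\}$ be the equator and $\Sigma_a=\{|\theta|<a\}$. For $\psi_1=\frac12\log\cos\theta$, the Hessian is $-\frac12\sec^2\theta$ in the $\theta$ direction and $\frac12\tan^2\theta$ in the tangential directions. Hence
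$$|\nabla\psi_1|=\tfrac12|\tan\theta|,\qquad\mathcal A\psi_1=\frac{3\tan^2\theta}{2(4+\tan^2\theta)}.\tag{4}$$

**Lemma 6.** *On $M$ there are a metric $g_0$, compact domains $D_1,D_2,D_3$ covering $M$, and smooth functions $\psi_i$ on $D_i$, such that:*

*(i) $D_1$ is isometric to a spherical band $\{|\theta|\le\theta_0\}$, and $\psi_1=\frac12\log\cos\theta$. The sets $D_2,D_3,\Sigma$ are pairwise disjoint.*

*(ii) $\psi_i$ is admissible on $D_i\setminus\Sigma$.*

*(iii) The function $\psi_0(x)=\max\{\psi_i(x):x\in D_i\}$ satisfies $\psi_0>\psi_i$ on $\partial D_i$. The set $\Gamma$ where two of $\psi_1,\psi_2,\psi_3$ agree is a compact smooth hypersurface.*

*If $M=S^n$, then $g_0$ is round.*

*Proof.* Let $D$ be $M$ minus an open coordinate ball. By inversion, identify a collar of $\partial D$ with $\{\frac12\le|y|\le4\}\subset\mathbb R^n$, so that $\partial D=\{|y|=4\}$. Give $D$ a metric $\hat g$ that is Euclidean on the collar.

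There is a smooth $f$ without critical points on $D$. Indeed, as in [FI], take a Morse function on $M$ and move its critical points into the removed ball by a diffeomorphism. Put $F=c_1e^{\Lambda f}$. Then
$$\mathcal A^\infty_{\hat g}F\ge\Lambda F\,(\Lambda|\nabla f|^2-2|\nabla^2f|)>0$$
for large $\Lambda$. Choose $c_1>0$ so that $|F|+|\nabla F|\le\frac1{100}$.

Let $\rho y$ be normal coordinates at the south pole of $S^n$. Replace the ball $\{|y|\le4\}$ by $D_2=D$. The resulting manifold is diffeomorphic to $M$. Interpolating on $\{\frac12\le|y|\le1\}$, choose $g_0$ round for $|y|\ge1$ and such that $\rho^{-2}g_0\to\hat g$ smoothly on $D$ as $\rho\to0$.

Put $\psi_2=\frac12\log(2\rho)+F$. For small $\rho$,
$$\mathcal A_{g_0}\psi_2=\rho^{-2}\mathcal A^{1/\rho}_{\rho^{-2}g_0}F>0 .$$
On $\{1\le|y|\le4\}$, the difference $\psi_1-\psi_2$ converges smoothly to $\frac12\log(|y|/2)-F$. This limit is negative at $|y|=1$, is positive at $|y|=4$, and has positive radial derivative.

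At the north pole define $D_3,\psi_3$ in the same way, taking for $D$ the Euclidean ball $\{|y|\le4\}$ and leaving the metric round. If $M=S^n$, do this at both poles. Take $\theta_0=\pi/2-\rho$. ∎

Let $\mathcal G$ be the set of smooth metrics that equal $g_0$ on some neighbourhood of $\Sigma$ and for which (ii) holds. By (4) and compactness, for $g\in\mathcal G$ and small $a>0$,
$$|\nabla\psi_i|\ge c_ga,\qquad\mathcal A\psi_i\ge c_ga^2\qquad\text{on }D_i\setminus\Sigma_a.\tag{5}$$

Sections 4–6 prove the following statement.

**Proposition 7.** *There are $0<\omega<\alpha$, depending only on $n$, with the following property. Let $g\in\mathcal G$ and $m_0\in\mathbb N$. Let $k=\sqrt{d(d+n-1)}$, where the integer $d$ is large in terms of $g$ and $m_0$. Then for every function $\varsigma:M\to\{\pm1\}$ there are $\tilde g\in\mathcal G$, a real function $u$ and a set $Z\subset M$ such that:*

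*(i) $\|\tilde g-g\|_{C^{m_0}}\le1/k$.*

*(ii) $u$ is an eigenfunction of $\tilde g$ with simple eigenvalue $k^2$, and $0$ is a regular value of $u$.*

*(iii) $\operatorname{vol}Z\le C_gk^{-\omega}$, and for each $x\notin Z$ there is $x'$ with $\operatorname{dist}(x,x')\le C_gk^{-1-\alpha}$ and $\varsigma(x')u(x)>0$.*

From now on $g\in\mathcal G$ is fixed and $k$ is large. Constants $c,C$ may depend on $g$ and on orders of differentiation or approximation, but not on $k$ or $\varsigma$. The exponents $\gamma,\varepsilon,\sigma,\alpha,\beta,\omega,K,P$ depend only on $n$.

## 4. The envelope

Put $b=k^{-\omega}$ and $r_*=k^{-1-\alpha}$. The exponents $\alpha$ and $\omega\le1/400$ are chosen below.

### Roots

Up to a finite union of compact hypersurfaces, partition $M$ into finitely many open sets. Choose each relatively compact in a chart in which $g$ has eigenvalues in $[0.99,1.01]$.

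In each open set take all cubes $Q$ of the dyadic grid of side $\simeq b^{141}$ such that $2Q$ lies in that set and misses $\Gamma\cup\overline{\Sigma_{5b}}$. These are the *roots*. They cover $M$ except for volume $Cb$. By (5) and Lemma 3 with $\mu=b^3$, they are cells of level $b^{15}$ for $\psi_0$.

### Rules

Each cell $Q$ in the construction has a level $t_Q\le t_*$ and a smooth function $\psi_Q$ on $2Q$ for which it is a cell, with $s=1$. For roots, $\psi_Q=\psi_0$. Write $r_Q$ for the side, $s_Q=|\nabla\psi_Q(x_Q)|$ for the slope, and $|Q|=r_Q^n$.

We define the children of $Q$ by applying one of three rules to its normalized data. Here $t=t_Q$.

- **R1.** If $t\le t_*^{6/5}$, use Lemma 4. The children are the nonexceptional cubes of part (iii), with level $t^{5/6}$, and the cubes of part (ii) that tile the rest, with level $t^{55}$.
- **R2.** If $t>t_*^{6/5}$ and $r_Q>r_*$, use Lemma 4. The children are all the cubes of part (ii), with level $t^{55}$.
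- **R3.** If $t>t_*^{6/5}$ and $r_Q\le r_*$, use Lemma 5. The children are the cubes of part (iii), with level $\mu_*^5$. The lake $L_Q$ is not subdivided.

Let $h_Q\ge0$ be the perturbation in the original variables, that is, $s_Qr_Q\,h((x-x_Q)/r_Q)$. A child $Q'$ receives $\psi_{Q'}=\psi_Q+h_Q$. Under R3 we use, in place of $h_Q$, the smooth branch given by Lemma 5(iii). In all cases
$$\psi_{Q'}\le\psi_Q+h_Q\ \text{ on }2Q'\subset2Q,\quad\text{with equality on }Q'.\tag{6}$$
Also $s_{Q'}r_{Q'}\le s_Qr_Q$, so $s_Qr_Q\le1$ for every cell.

### The cost

With $\sigma=\varepsilon/1000$, define $\Theta=\Theta_1+\Theta_2$ by
$$\Theta_1(Q)=t_Q^{-\varepsilon}r_Q^{-\sigma}\frac1{|Q|}\int_Q|\nabla\psi_Q|^{-\gamma}dx,\qquad\Theta_2(Q)=t_Q^{-\varepsilon}\max(1,r_*/r_Q)^{\sigma}.$$

**Lemma 8.** *There are $\gamma\in(0,1]$, $\varepsilon\in(0,\gamma/100]$ and $C$, depending only on $n$ and not on $r_*$, such that for every cell $Q$,*
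$$\sum_{Q'\text{ child of }Q}|Q'|\,\Theta(Q')\le|Q|\,(\Theta(Q)+C).$$

*Proof.* For a child $Q'$ put
$$w_1=\frac{\int_{Q'}|\nabla\psi_{Q'}|^{-\gamma}}{\int_Q|\nabla\psi_Q|^{-\gamma}},\qquad w_2=\frac{|Q'|}{|Q|},\qquad\Lambda=\Bigl(\frac{t_{Q'}}{t_Q}\Bigr)^{-\varepsilon}\Bigl(\frac{r_{Q'}}{r_Q}\Bigr)^{-\sigma}.$$
Then $|Q'|\Theta_i(Q')\le w_i\Lambda\,|Q|\Theta_i(Q)$ for $i=1,2$.

Under R1, Lemma 4 gives $\sum w_i\le1$, and the children of level $t^{55}$ have total weight at most $t^{3/4}$. For these children $\Lambda\le t^{-55\varepsilon}$. For the others $\Lambda\le t^{\varepsilon/10}$. Thus
$$\sum w_i\Lambda\le(1-t^{3/4})\,t^{\varepsilon/10}+t^{3/4-55\varepsilon}.$$
The right side is convex in $\varepsilon$ and equals $1$ at $\varepsilon=0$. At $\varepsilon=1/100$ it is at most $t^{1/1000}+t^{1/5}\le1$. So it is at most $1$ for all $\varepsilon\le1/100$.

Under R2, $\sum w_1\le1-\gamma t_*^{18}$. Under R3, $\sum w_2\le1-\mu_*$ and $w_1\le(2/\mu_*)^\gamma w_2$. Choose $\gamma$ so that $(2/\mu_*)^\gamma(1-\mu_*)<1$. The three sums just estimated are then bounded by a dimensional constant less than $1$.

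Under R2 and R3 we have $\Lambda\le C_n^\varepsilon$. So for small $\varepsilon$ we get $\sum w_i\Lambda\le1$ in those three cases.

The remaining case is $i=2$ under R2. There $\Theta_2(Q)\le1/t_*$, so $\sum|Q'|\Theta_2(Q')\le C|Q|$. ∎

Fix these $\gamma$ and $\varepsilon$, and set $\alpha=\sigma/\gamma\le10^{-5}$.

### Stopping

Starting from the roots, apply the rules repeatedly, but *stop* at any cell with $\Theta(Q)>b^{-3}$. By (5), roots have $\Theta\le b^{-2}$, so they are not stopped. A cell that is not stopped satisfies
$$t_Q\ge b^{3/\varepsilon},\qquad r_Q\ge b^{3/\sigma}r_*,\qquad s_Q\ge\tfrac12b^{3/\gamma}r_Q^{-\alpha}.$$
For its children,
$$t_{Q'}\ge\min(t_Q^{55},\mu_*^5),\qquad r_{Q'}/r_Q\ge\min(t_Q^{518},\mu_*^{48}),\qquad s_{Q'}\ge\mu_*s_Q .$$
Hence there is $K\ge1$, independent of $\omega$, such that for large $k$ every cell, stopped or not, satisfies
$$t_Q\ge b^K,\qquad r_Q\ge b^Kr_*,\qquad s_Q\ge b^Kr_Q^{-\alpha}.\tag{7}$$

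Now set
$$\omega=\frac{\alpha^2}{400K},\qquad\beta=\frac{\alpha^2}{3}.$$
Since $kr_*^{1-\alpha}=k^{\alpha^2}$, (7) gives
$$r_Q\ge k^{-2},\qquad s_Q\le k^2,\qquad ks_Qr_Q\ge b^{2K}k^{\alpha^2}\ge k^{\alpha^2/2}.\tag{8}$$
The last inequality is the purpose of the construction: $k\psi_Q$ varies by a power of $k$ across every cell, including those far smaller than a wavelength.

By (8) there are at most $C\log k$ generations. The stopped cells and the lakes tile the roots. Summing Lemma 8 over all cells that are not stopped gives
$$b^{-3}\sum_{Q\text{ stopped}}|Q|\le C(b^{-2}+\log k).\tag{9}$$

Define the envelope by $\Psi=\psi_0+\sum h_Q$, summed over the cells that are not stopped. Let $\mathcal L$ be the family of cells to which R3 was applied. For $Q\in\mathcal L$, let $L_Q,\vartheta_Q,c_Q$ be the lake, the cutoff and the height $c_L$ from Lemma 5, in the original variables. Put
$$X=M\setminus\Bigl(\Sigma_b\cup\bigcup_{Q\in\mathcal L}L_Q\Bigr).$$

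**Proposition 9.** *The function $\Psi$ is $k^3$-Lipschitz and equals $\frac12\log\cos\theta$ on $\Sigma_{5b}$. Moreover:*

*(E1) $\operatorname{vol}(M\setminus\bigcup_{\mathcal L}L_Q)\le Cb$.*

*(E2) For $Q\in\mathcal L$, we have $k(c_Q-\Psi)\ge k^\beta$ on $L_Q$ and $k(\Psi-c_Q)\ge k^\beta$ on $T(\vartheta_Q)$.*

*(E3) For each $x\in X$ there are $r\in[k^{-3},b^2]$ and a smooth $\psi\le\Psi$ on $B(x,r)$ with $\psi(x)=\Psi(x)$, such that, with $s=|\nabla\psi(x)|>0$ and $S=\sqrt{1+s^2}$,*
$$r|\nabla^2\psi|+r^2|\nabla^3\psi|\le s\ \text{ on }B(x,r),\qquad k^\beta\le kSr\le k,\qquad\frac rS\,\mathcal A\psi(x)\ge k^{-\beta/10}.$$

*Proof.* Each $h_Q$ is nonnegative and supported in the interior of $Q$. Together with (6), this gives the following facts.

- For every cell, $\Psi\ge\psi_Q$ on $2Q$.
- If $Q$ is stopped, then $\Psi=\psi_Q$ on $Q$.
- If $Q\in\mathcal L$, then $\Psi\ge\psi_Q+h_Q$ on $Q$, with equality on $L_Q$.
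- Outside the roots, $\Psi=\psi_0$.

The Lipschitz bound and (E2) now follow from (8) and Lemma 5. Property (E1) follows from (9).

For (E3), suppose first that $x$ lies in a stopped cell $Q$. Take $\psi=\psi_Q$ and $r=r_Q/4$. The derivative bound follows from the choice of $t_*$. The bounds on $kSr$ follow from (8) and $s_Qr_Q\le1$. By (7),
$$\frac rS\,\mathcal A\psi(x)\ge c\,t_Q^{10}\,\frac sS\ge c\,b^{11K}\ge k^{-\beta/10}.$$

Otherwise $x$ lies outside the roots. Take $r=b^2$ and a branch $\psi_i$ with $\psi_i(x)=\psi_0(x)$. By Lemma 6(iii), it is defined on $B(x,r)$. By (5), $cb\le s\le C$ and $(r/S)\mathcal A\psi(x)\ge cb^4$. These bounds imply all three inequalities. ∎

## 5. An approximate eigenfunction

For a real function $f$, let $\mathcal Jf=e^{-k\Psi}(f,\nabla f)$. This is a section of $\mathbb R\oplus TM$. Determinants are taken in orthonormal frames.

**Lemma 10 (packets).** *Fix $m\ge2$. For large $k$ and every $x\in X$, there are real $f_0,\dots,f_n\in C_c^\infty(B(x,b^2))$ with $|\det(\mathcal Jf_0,\dots,\mathcal Jf_n)(x)|\ge1$ and*
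$$|\nabla^jf_i|\le Ck^{4j}e^{k\Psi},\qquad|\nabla^j(\Delta+k^2)f_i|\le k^{-m}e^{k\Psi}\qquad(j\le m).$$

*Proof.* Take $\psi,r,s,S$ from (E3) and put $N=kSr$. Use coordinates $y\mapsto\exp_x(ry)$, $|y|<1$, and the metric $r^{-2}g$. This metric is $I+O(|y|^2)$ and has uniformly bounded derivatives of each order. Up to the factor $r^{-2}$, the operator becomes $\Delta+N^2S^{-2}$. By (E3),
$$\frac{\psi-\psi(x)}{Sr}=p\cdot y+\tfrac12H(y,y)+O(|y|^3),\qquad|H|\le|p|=s/S<1 .$$
After a rotation, $e_n\perp p$ and $\mu:=H(e_n,e_n)+H(p,p)\ge N^{-1/10}$.

*The phase.* Put $H_1=H-\frac{\mu}{1+|p|^2}I$. Then $H_1(p,p)+H_1(e_n,e_n)=0$ and $|H_1|\le2|p|$. The first identity is exactly the compatibility condition for a real symmetric matrix $H_2$ with
$$H_2e_n=H_1p,\qquad H_2p=-H_1e_n .$$
Choose $H_2$ to vanish as a form on $\{p,e_n\}^\perp$. Then $|H_2|\le C$. With $\zeta=p+\mathrm ie_n$ and the bilinear dot product,
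$$\zeta\cdot\zeta=-S^{-2},\qquad(H_1+\mathrm iH_2)\zeta=0 .$$
So $\phi=\zeta\cdot y+\frac12(H_1+\mathrm iH_2)(y,y)$ satisfies $\langle\nabla\phi,\nabla\phi\rangle+S^{-2}=O(|y|^2)$.

Since $\zeta_n=\mathrm i$, the equation $\zeta\cdot Dq=q_0$ for homogeneous polynomials has a unique solution with any prescribed restriction to $\{y_n=0\}$, with bounds uniform in $\zeta$. Fix a large integer $J$. Solving degree by degree, add terms of degrees $3,\dots,J$ to $\phi$, with bounded coefficients, so that
$$\langle\nabla\phi,\nabla\phi\rangle+S^{-2}=O(|y|^J).$$

*The amplitudes.* Let $\mathcal T=2\langle\nabla\phi,\nabla\,\cdot\,\rangle+\Delta\phi$. In the same way, find polynomials $a_0,\dots,a_J$ with bounded coefficients such that
$$\mathcal Ta_0=O(|y|^J),\qquad\mathcal Ta_l+\Delta a_{l-1}=O(|y|^J)\quad(1\le l\le J).$$
On $\{y_n=0\}$ we require $a_l=0$ for $l\ge1$, and we require $a_0$ to equal one of $1,y_1,\dots,y_{n-1}$. Call the $n$ resulting sums $\sum_lN^{-l}a_l$ respectively $a^{(0)},\dots,a^{(n-1)}$.

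Let $\chi$ be a cutoff supported in the unit ball and equal to $1$ on the half ball. Set
$$F_i=e^{k\Psi(x)}\chi(N^{2/5}y)\,e^{N\phi}a^{(i)},\qquad f_i=\operatorname{Re}F_i\ \ (i<n),\qquad f_n=\operatorname{Im}F_0 .$$

*Estimates.* On the support, $|y|\le N^{-2/5}\ll\mu$. The cubic terms are therefore absorbed by the gap $H-H_1\ge\frac\mu2I$, and
$$k\Psi(x)+N\operatorname{Re}\phi\le k\psi-\tfrac18N\mu|y|^2\le k\Psi-\tfrac18N\mu|y|^2 .$$
Each derivative in the original variables costs at most $CN/r\le Ck^4$. Terms containing a derivative of $\chi$ carry a factor $\exp(-cN^{1/10})$. The equations for $\phi$ and the $a_l$ then give
$$|\nabla^j(\Delta+k^2)F_i|\le Ck^{4j+8}N^{-2J/5}e^{k\Psi}\qquad(j\le J).$$
Since $N\ge k^\beta$, a large $J$ gives the required bounds.

Finally, consider the matrix of values and first $y$-derivatives of $e^{-k\Psi(x)}f_0,\dots,e^{-k\Psi(x)}f_n$ at $0$. By the data prescribed on $\{y_n=0\}$, it is triangular with diagonal $1,\dots,1,N+O(1)$. In the original variables its determinant is $r^{-n}(N+O(1))\ge1$. ∎

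**Lemma 11 (nonvanishing jets).** *Let $M'$ be a closed Riemannian $\nu$-manifold, $X_0\subset M'$ and $\Lambda\ge1$. Let $X_1$ be the $1/\Lambda$-neighbourhood of $X_0$. Let $V_0,\dots,V_l$, with $l\le\Lambda$, be locally $\Lambda$-Lipschitz sections of $\mathbb R\oplus TM'$ over $X_1$. Suppose that at each point of $X_1$ some $\nu+1$ of $V_1,\dots,V_l$ have determinant at least $\frac12$ in absolute value. Then there are $a_i\in[-1,1]$ with*
$$\Bigl|V_0+\sum_{i\ge1}a_iV_i\Bigr|\ge c_{M'}\Lambda^{-2\nu}\quad\text{on }X_0 .$$

*Proof.* Choose the $a_i$ independently and uniformly, and call the sum $V$. At each point of $X_1$, the vector $V$ has probability density at most $1$. So, given $\delta\in(0,1)$, some choice satisfies $\operatorname{vol}\{x\in X_1:|V|\le2\delta\}\le C\delta^{\nu+1}$.

The section $V$ is locally $2\Lambda^2$-Lipschitz. If $|V|\le\delta$ at a point of $X_0$, the set above contains a ball of radius $\delta/(2\Lambda^2)$, whose volume is at least $c\delta^\nu\Lambda^{-2\nu}$. This is impossible when $\delta$ is a small multiple of $\Lambda^{-2\nu}$. ∎

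In the rest of this section, the exponent $P$ may increase from line to line. It never depends on $m$.

**Proposition 12.** *Fix $m$. For large $k$ there are a smooth real function $U$ and a positive function $W$ on $M$ such that:*

*(U1) $|\nabla^jU|\le k^{P(j+1)}W$ and $|\nabla^j(\Delta+k^2)U|\le k^{-m}W$ for $j\le m$.*

*(U2) $|U|+|\nabla U|\ge k^{-P}W$.*

*(U3) On $\Sigma_{b/2}$, $U$ is a constant multiple of $(\cos\theta)^dY$, where $Y$ is a spherical harmonic of degree $d$ on $S^{n-1}$.*

*(U4) For each $x\in\bigcup_{\mathcal L}L_Q$ there is $x'$ with $\operatorname{dist}(x,x')\le Cr_*$ and $\varsigma(x')U(x)>0$.*

*Proof.* *The equatorial term.* Let $Y_1,\dots,Y_l$ be a real orthonormal basis of the spherical harmonics of degree $d$ on $S^{n-1}$, for normalized measure. Here $l\le Ck^{n-2}$. By rotation invariance,
$$\sum_i(Y_i,\nabla Y_i)^{\otimes2}=l\cdot\operatorname{diag}\Bigl(1,\tfrac{d(d+n-2)}{n-1}I\Bigr).$$
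This matrix has determinant at least $l^n$. By the Cauchy–Binet formula, at each point some $n$ of these jets have determinant at least $1$ in absolute value. Lemma 11 and Bernstein's inequality give a harmonic $Y$ with
$$|Y|+|\nabla Y|\ge k^{-P},\qquad|\nabla^jY|\le C_jk^{n+j}.$$
The function $(\cos\theta)^dY$ is the restriction to $S^n$ of a homogeneous harmonic polynomial of degree $d$. So it solves $(\Delta+k^2)v=0$ on $\Sigma_{5b}$, where $g$ is round for large $k$.

Let $\vartheta_0$ be a fixed cutoff function of $\theta/b$, equal to $1$ on $\Sigma_{3b}$ and supported in $\Sigma_{4b}$. Put $c_0=b^2+\log\cos\theta$. Then $c_0-\Psi=b^2+\frac12\log\cos\theta$ on $\Sigma_{5b}$, so
$$k(c_0-\Psi)\ge k^\beta\ \text{ on }\Sigma_b,\qquad k(\Psi-c_0)\ge k^\beta\ \text{ on }T(\vartheta_0).\tag{10}$$

*The lake terms.* For $Q\in\mathcal L$ we have $kr_Q\le k^{-\alpha}$. Solve $(\Delta+k^2)v_Q=0$ in the coordinate ball of radius $nr_Q$ about $x_Q$, with boundary value $1$. After rescaling to unit size, the zeroth-order coefficient is $(kr_Q)^2\to0$. Standard elliptic estimates give $\frac12\le v_Q\le2$ and $|\nabla^jv_Q|\le C_jk^{2j}$ on $Q$. The cutoffs $\vartheta_Q$ obey the same derivative bounds, since they are rescaled from a finite list.

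Let $\varsigma_Q$ be the value of $\varsigma$ at the centre of the largest cube in $\mathcal L$ that contains $Q$. Define
$$U_0=e^{kb^2}\vartheta_0\,(\cos\theta)^dY+\sum_{Q\in\mathcal L}\varsigma_Q\,e^{kc_Q}\vartheta_Qv_Q .$$
Any two cubes in $\mathcal L$ are nested or have disjoint interiors. So at any point at most $C\log k$ lake terms are nonzero, and they all have the same sign. None meets the support of the equatorial term.

*The weight.* Let $\Phi(x)$ be the maximum of $\Psi(x)$ and of those $c_i(x)$, $i\in\{0\}\cup\mathcal L$, for which $x\in\operatorname{supp}\vartheta_i$. Put $W=e^{k\Phi}$. By (E2) and (10), $\Psi>c_i$ on $T(\vartheta_i)$, which contains the boundary of $\operatorname{supp}\vartheta_i$. Hence $\Phi$ is $k^3$-Lipschitz.

Since $k-d=O(1)$, we have $|\nabla^jU_0|\le k^{P(j+1)}W$. The error of the $i$-th term is supported in $T(\vartheta_i)$, so
$$|\nabla^j(\Delta+k^2)U_0|\le k^{P(j+1)}e^{-k^\beta}W .$$
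If $\Phi(x)>\Psi(x)$, then $\Phi(x)=c_i(x)$ for some $i$ with $\vartheta_i=1$ near $x$. There is no cancellation between the terms of $U_0$, so
$$|U_0|+|\nabla U_0|\ge k^{-P}W\quad\text{where }\Phi>\Psi.\tag{11}$$

*The packets.* The sections $\mathcal Jf_i$ of Lemma 10 are bounded by $Ck^4$ and are $Ck^8$-Lipschitz. So for some $P_0=P_0(n)$, their determinant stays at least $\frac12$ in absolute value on $B(x,2k^{-P_0})$.

Take these packets at the points of a maximal $k^{-P_0}$-separated subset of $X$. There are at most $k^P$ of them. Let $U_1$ be a linear combination of them with coefficients in $[-1,1]$, and put $U=U_0+U_1$. For every choice of coefficients,
$$|U_1|+|\nabla U_1|\le k^Pe^{k\Psi}.\tag{12}$$
Property (U1) holds if Lemma 10 is used with a sufficiently large order. Property (U3) holds because the packets vanish on $\Sigma_{b/2}$. On $L_Q$ we have $\varsigma_QU_0\ge\frac12e^{kc_Q}$, so (U4) follows from (E2) and (12).

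It remains to arrange (U2). Let $X_0=\{W\le k^{P_1}e^{k\Psi}\}$. If $P_1=P_1(n)$ is large, (11) and (12) give (U2) outside $X_0$.

By (E2) and (10), $X_0\subset X$. On the $k^{-4}$-neighbourhood of $X_0$ we have $W\le Ck^{P_1}e^{k\Psi}$, so $\mathcal JU_0$ is locally $k^P$-Lipschitz there. Apply Lemma 11 with $V_0=\mathcal JU_0$, with the jets of the packets as the other $V_i$, and with $\Lambda=k^P$. It gives coefficients for which $|\mathcal JU|\ge k^{-P}$ on $X_0$, after increasing $P$. This proves (U2) on $X_0$. ∎

## 6. Proof of Proposition 7

Call a quantity *negligible* if, by taking $m$ large in Proposition 12, any prescribed $C^j$ norm of it can be made smaller than any prescribed negative power of $k$.

**Step 1: a weighted equation.** Put $R=(\Delta+k^2)U$ and $E=U^2+|\nabla U|^2>0$. Define
$$a=1-\frac{RU}{E},\qquad\rho=1-k^{-2}\Bigl(\frac{RU}{E}-\operatorname{div}\frac{R\,\nabla U}{E}\Bigr).$$
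Direct differentiation gives
$$\operatorname{div}(a\nabla U)+k^2\rho U=0 .$$
Every term in a derivative of $a-1$ or $\rho-1$ contains a factor $\nabla^jR$, and the powers of $W$ cancel when it is estimated by (U1) and (U2). Since $P$ does not depend on $m$, both $a-1$ and $\rho-1$ are negligible. They vanish on $\Sigma_{b/2}$.

**Step 2: a conformal factor.** Let $q=\frac{n+2}{n-2}$. We solve
$$k^{-2}\operatorname{div}(a\nabla z)+\rho(1+z)=a^{n/(n-2)}(1+z)^q.\tag{13}$$
This is equivalent to
$$\begin{aligned}(q-1-k^{-2}\Delta)z={}&k^{-2}\operatorname{div}((a-1)\nabla z)+(\rho-1)(1+z)\\&-(a^{n/(n-2)}-1)(1+z)^q-\bigl((1+z)^q-1-qz\bigr).\end{aligned}$$
The inverse of the operator on the left has norm $O(1)$ on $H^j$, and norm $O(k^2)$ from $H^{j-2}$ to $H^j$. For an integer $j>n/2$, the contraction principle therefore applies on the ball in $H^j$ of radius $C(\|a-1\|_{C^j}+\|\rho-1\|_{C^j})$. By Sobolev embedding and elliptic regularity, it gives a smooth negligible solution $z$.

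Let $\chi$ be a cutoff at scale $b$ that vanishes on $\Sigma_{b/8}$ and equals $1$ outside $\Sigma_{b/4}$. Put
$$w=1+\chi z,\qquad u=U/w,\qquad\tilde a=aw^2,\qquad\tilde\rho=\rho w^2+k^{-2}w\operatorname{div}(a\nabla w).$$
Then $\operatorname{div}(\tilde a\nabla u)+k^2\tilde\rho u=0$. On $\Sigma_{b/8}$ we have $\tilde a=\tilde\rho=1$. By (13), the identity $\tilde\rho=\tilde a^{n/(n-2)}$ holds everywhere outside the shell $\{b/8\le|\theta|\le b/4\}$.

**Step 3: the metric.** Near the shell, (U3) gives $|\partial_\theta U|=d\,|\tan\theta|\,|U|\ge|U|$. So by (U2), $|\nabla u|\ge ck^{-P}W$ there. Define
$$\tilde g=Bg+(A-B)\frac{du\otimes du}{|du|^2},\qquad A=\frac{\tilde\rho}{\tilde a},\qquad B=(\tilde a\tilde\rho)^{1/(n-1)}.$$
Outside the shell $A=B$, and we take the second term to be zero. Hence $\tilde g$ is smooth, $\tilde g=g$ on $\Sigma_{b/8}$, and $\tilde g-g$ is negligible. By (5), $\tilde g\in\mathcal G$.

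The volume density of $\tilde g$ relative to $g$ is $A^{1/2}B^{(n-1)/2}=\tilde\rho$, and $\nabla_{\tilde g}u=A^{-1}\nabla u$. Therefore
$$\Delta_{\tilde g}u=\tilde\rho^{-1}\operatorname{div}(\tilde a\nabla u)=-k^2u .$$
The function $u$ has the same sign as $U$, and $0$ is a regular value by (U2). Take $Z=M\setminus\bigcup_{\mathcal L}L_Q$. By (E1) and (U4), everything in Proposition 7 is now proved except simplicity.

**Step 4: simplicity.** Choose a zero of $u$ in $\Sigma_{b/8}\setminus\Sigma$. Along the meridian through it, within this band, $u$ vanishes and $|\nabla u|^2$ is a positive multiple of $(\cos\theta)^{2d-2}$. So $u$ and $|\nabla u|^2$ have independent differentials at that point. Let $O$ be a small coordinate box around it, with closure disjoint from $\Sigma$, whose first two coordinates are $u$ and $|\nabla u|^2$.

Suppose $v$ is a real eigenfunction with eigenvalue $k^2$ that is not a multiple of $u$. We claim that $dv\wedge du\ne0$ somewhere in $O$. Otherwise $v=F(u)$ on $O$, and
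$$F''(u)|\nabla u|^2=k^2\bigl(uF'(u)-F(u)\bigr).$$
Since $u$ and $|\nabla u|^2$ are independent coordinates, both sides vanish. So $v$ is a multiple of $u$ on $O$, and hence on $M$ by unique continuation. This proves the claim.

As $n-1\ge2$, there is a smooth field $\mathcal B$ of $\tilde g$-symmetric trace-free endomorphisms, supported in $O$, with
$$\mathcal B\nabla u=0,\qquad\int\langle\mathcal B\nabla v,\nabla v\rangle>0 .$$
The metrics $g_\tau=\tilde g(e^{-\tau\mathcal B}\cdot,\cdot)$ have the same volume form, the same $\nabla u$ and the same $|\nabla u|^2$ as $\tilde g$. So $u$ remains an eigenfunction with eigenvalue $k^2$.

For small $\tau\ne0$ the multiplicity of $k^2$ is strictly smaller. If not, the eigenspaces converge to that of $\tilde g$ along a sequence $\tau\to0$. There are then eigenfunctions $v_\tau\to v$ in $H^1$, all with eigenvalue $k^2$. Subtracting the two weak equations gives
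$$\int\langle(e^{\tau\mathcal B}-I)\nabla v_\tau,\nabla v\rangle=0 .$$
Dividing by $\tau$ and letting $\tau\to0$ contradicts the choice of $\mathcal B$.

The box $O$ keeps its defining property under this perturbation. So finitely many arbitrarily small perturbations make $k^2$ simple, while keeping $u$ fixed and the metric in $\mathcal G$. This proves Proposition 7. ∎

## 7. Proof of Theorem 1

Set $\kappa=\omega/4$. We apply Proposition 7 with three choices of $\varsigma$.

**(a)** Take $\varsigma\equiv-1$. Then $\operatorname{vol}\{u>0\}\le Ck^{-\omega}<\lambda^{-\kappa}$ for large $k$.

**(b)** Fix a countable family of sets $E_l\subset M$ whose boundaries have measure zero and which approximate every measurable set in measure. Take $\varsigma=1$ on $E_l$ and $\varsigma=-1$ elsewhere. Then $E_l\,\triangle\,\{u>0\}$ lies in the union of $Z$ and the $Ck^{-1-\alpha}$-neighbourhood of $\partial E_l$. Its volume tends to $0$ as $k\to\infty$.

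**(c)** Put $\delta=k^{-1-\alpha/2}$, and take $\varsigma(x)=(-1)^{\lfloor x_1/\delta\rfloor}$ on a fixed coordinate cube $I$. Since $k^{-1-\alpha}/\delta\to0$, the sign of $u$ agrees with $\varsigma$ on $I$ outside a set of volume $o(1)$. So the set
$$G=\{x\in\tfrac12I:\ u(x)\,u(x+\delta e_1)<0\}$$
has volume at least $c>0$.

On a line parallel to $e_1$, each zero of $u$ accounts for length at most $\delta$ of $G$. Integrate over these lines, and apply the area formula to the projection of the smooth hypersurface $\{u=0\}$ along $e_1$. For large $k$ this gives
$$\mathcal H^{n-1}\{u=0\}\ge c/\delta=ck^{1+\alpha/2}>\lambda^{1/2+\kappa}.$$

**Passage to one metric.** Let $\overline{\mathcal G}$ be the closure of $\mathcal G$ in the space of smooth metrics with the $C^\infty$ topology. It is nonempty and completely metrizable.

For $i,l\in\mathbb N$, consider the three conditions
$$\operatorname{vol}\{u>0\}<\lambda^{-\kappa},\qquad\operatorname{vol}(E_l\,\triangle\,\{u>0\})<1/i,\qquad\mathcal H^{n-1}\{u=0\}>\lambda^{1/2+\kappa}.$$
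For each condition, form the set of metrics in $\overline{\mathcal G}$ that have a simple eigenvalue $\lambda>i$ with an eigenfunction $u$ satisfying the condition and having $0$ as a regular value.

Each such set is open. Indeed, a simple eigenvalue and its normalized eigenfunction depend continuously on the metric, the latter in $C^\infty$. At a regular value, the three measured quantities are continuous as well. Each set is dense, by Proposition 7 and (a)–(c) above.

By Baire's theorem, the intersection of these countably many sets is dense in $\overline{\mathcal G}$. Every metric in the intersection satisfies (a), (b) and (c) of Theorem 1. If $M=S^n$, the round metric belongs to $\mathcal G$, which gives the last assertion. ∎

## References

[DF] H. Donnelly and C. Fefferman, *Nodal sets of eigenfunctions on Riemannian manifolds*, Invent. Math. 93 (1988), 161–183.

[DSZ] N. Dencker, J. Sjöstrand and M. Zworski, *Pseudospectra of semiclassical (pseudo-)differential operators*, Comm. Pure Appl. Math. 57 (2004), 384–415.

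[FI] A. V. Fursikov and O. Yu. Imanuvilov, *Controllability of Evolution Equations*, Lecture Notes Series 34, Seoul National University, 1996.

[L1] A. Logunov, *Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture*, Ann. of Math. 187 (2018), 241–262.

[L2] A. Logunov, *Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure*, Ann. of Math. 187 (2018), 221–239.

[LM] A. Logunov and E. Malinnikova, *Review of Yau's conjecture on zero sets of Laplace eigenfunctions*, Current Developments in Mathematics 2018, 179–212; arXiv:1908.01639.

[Ma] D. Mangoubi, *Local asymmetry and the inner radius of nodal domains*, Comm. Partial Differential Equations 33 (2008), 1611–1621.

[MT] Á. D. Martínez and F. Torres de Lizaur, *Distribution symmetry of toral eigenfunctions*, Rev. Mat. Iberoam. 38 (2022), 1371–1382.

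[MW] S. Muirhead and I. Wigman, *Sign-balance of random Laplace eigenfunctions*, arXiv:2604.22567.

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.

[NPS] F. Nazarov, L. Polterovich and M. Sodin, *Sign and area in nodal geometry of Laplace eigenfunctions*, Amer. J. Math. 127 (2005), 879–910.

[O1] OpenAI, *Sharp nodal length on smooth surfaces*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *Smooth counterexamples to Yau's nodal upper bound in dimensions three and four*, preprint, September 2026, github.com/openai/math.

[O3] OpenAI, *Power-law violations of Yau's nodal upper bound*, preprint, September 2026, github.com/openai/math.

[SZ] C. D. Sogge and S. Zelditch, *Lower bounds on the Hausdorff measure of nodal sets*, Math. Res. Lett. 18 (2011), 25–37.

[W] Z. Wang, *Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions*, arXiv:2609.11444.
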